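\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\qed}{\hfill{\rule{7pt}{7pt}}\smallskip}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Sw}{{\rm Sw}}
\newcommand{\oSw}{\overline{\rm Sw}}
\newcommand{\sw}{{\rm sw}}
\newcommand{\osw}{\overline{\rm sw}}
\newcommand{\cc}{{\rm cc}}
\newcommand{\spe}{{\rm sp}}
\newcommand{\TrB}{{\rm Tr}^{\rm Br}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cO}{{\cal O}}
\newcommand{\Z}{{\mathbb Z}}
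\newcommand{\Q}{{\mathbb Q}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\tG}{\widetilde\Gamma}

\begin{document}

\title{The conductor formula over a local field\\ of any characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To a constructible sheaf on a variety over a local field with perfect residue field, we attach a Swan class in the Chow group of $0$-cycles of the closed fiber of a compactification. We prove that it commutes with direct images with compact support. The identity holds with integer coefficients, and with no assumption on the characteristic of the field or on the ramification of the sheaf.

We then show that the class agrees rationally on the closed fiber with the Swan class of Kato and Saito, whenever the latter is defined. This extends their conductor formula from mixed to equal characteristic, and refines it in mixed characteristic to an identity that retains torsion.
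\end{abstract}

\section*{Introduction}

\subsection*{0.1 The aim of this paper}

Throughout, $K$ is a complete discrete valuation field whose residue field $F$ is perfect of characteristic $p>0$. We put $S=\Spec\cO_K$, and $\Lambda=\overline{\mathbb F}_\ell$ for a prime $\ell\ne p$.

Let $\cF$ be a constructible $\Lambda$-sheaf on a separated $K$-scheme $U$ of finite type. When $K$ has characteristic $0$, Kato and Saito \cite{KS} define a total Swan class
$$\oSw_U\cF\in F_0G(\partial_FU)_{\Q(\zeta_{p^\infty})}
=\varprojlim_X\,F_0G(X_F)\otimes\Q(\zeta_{p^\infty}).$$
Here $X$ runs over the compactifications of $U$ over $S$, and $F_0G$ is the subgroup generated by closed points in the Grothendieck group of coherent sheaves. Their main theorem \cite[Theorem 7.5.1]{KS}, which builds on Bloch's conductor formula \cite{Bl,KS0}, is the identity
$$\oSw_VRf_!\cF=f_!\,\oSw_U\cF \leqno{\rm (0.1)}$$
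for a morphism $f\colon U\to V$.

This theorem has two restrictions. The first is the hypothesis ${\rm char}\,K=0$. In characteristic $p$, a Swan class is defined in \cite{KS} only for sheaves that are tame on the generic fiber, and no general conductor formula is proved for it. The second is that the construction uses alterations and so loses all torsion. If $F$ is finite, for example, (0.1) is only an equality of degrees on connected components. We remove both restrictions.

Conductor formulas in equal characteristic are known in the geometric situation of a variety fibered over a curve. See Tsushima \cite{Ts} for a cohomological approach, Saito \cite{Sa} for the approach by characteristic cycles, and \cite{Abe,BXY,SXY} for later work. Here $U$ and $\cF$ need not come from such a fibration.

\subsection*{0.2 The conductor formula}

Put $CH_0(\partial_FU)=\varprojlim_XCH_0(X_F)$. This group is covariant in $U$, and it is $\Z$ for $U=\Spec K$. We treat the Swan conductor $\Sw_K$ and the total dimension $\Sw_K+\dim$ together, by means of an integer parameter $n$.

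\medskip
\noindent{\bf Theorem 1} {\rm (Theorem \ref{thmcf})}
{\em Let $K$ be of any characteristic and let $n\in\Z$. For every separated $K$-scheme $U$ of finite type and every constructible $\Lambda$-sheaf $\cF$ on $U$, there is a canonical class
$$\osw^{(n)}_U\cF\in CH_0(\partial_FU),$$
additive in $\cF$ and equal to $\Sw_K\cF+n\dim\cF$ for $U=\Spec K$. For every morphism $f\colon U\to V$ we have
$$\osw^{(n)}_VRf_!\cF=f_!\,\osw^{(n)}_U\cF\qquad\text{in }CH_0(\partial_FV).\leqno{\rm (0.2)}$$}

The same statement for $\overline\Q_\ell$-sheaves follows by reduction modulo $\ell$.

\subsection*{0.3 Comparison with the classes of Kato and Saito}

If $\cF$ is locally constant of rank $r$, we put $\sw_U\cF=\osw^{(0)}_U\cF-r\cdot\osw^{(0)}_U\Lambda$. The next theorem shows that (0.2) contains (0.1). Its proof takes up the second half of the paper.

\medskip
\noindent{\bf Theorem 2} {\rm (Theorem \ref{thmcomp})}
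{\em {\rm 1.} Let $K$ be of any characteristic, let $U$ be regular, and let $\cF$ be locally constant and tamely ramified on the generic fiber, so that $\Sw_U\cF$ is defined by {\rm \cite[Definition 7.2.4]{KS}}. Then $\sw_U\cF$ and $\Sw_U\cF$ have the same image in $F_0G(\partial_FU)_{\Q(\zeta_{p^\infty})}$.

{\rm 2.} If ${\rm char}\,K=0$, the image of $\osw^{(1)}_U\cF$ is $\oSw_U\cF$, for all $U$ and all constructible $\cF$.}
\medskip

The value $n=1$ in the second assertion comes from the normalization of the self-intersection of the log diagonal; see Remark \ref{rmknorm}. From Theorems 1 and 2 we obtain the following statement, which involves only the classes of \cite{KS}.

\medskip
\noindent{\bf Corollary 3} {\rm (Corollary \ref{corKS})}
{\em Under the assumptions of Theorem {\rm 2.1}, with $\cF$ of constant rank, the formula
$$\Sw_KH^*_c(U_{\bar K},\cF)=\rank\cF\cdot\Sw_KH^*_c(U_{\bar K},\Lambda)+\deg\Sw_U\cF$$
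and its relative version hold in any characteristic.}
\medskip

For sheaves that are wild on the generic fiber, Theorem \ref{thmexpl} still expresses our class rationally by intersection products with the log diagonal. The class $\Sw_U\cF$ of \cite{KS} is supported on the wild ramification locus. As in (0.1), we consider only its image on the whole closed fiber, and we prove nothing about smaller supports.

\subsection*{0.4 The construction}

The inertia group of $K$ acts on the nearby cycles of $\cF$. Applying the Swan conductor to this action gives a virtual sheaf on $X_{\bar F}$, and we define $\osw^{(0)}_U\cF$ to be its characteristic class. For this we need a characteristic class $\cc$ with values in the integral Chow group. We characterize it by its values on skyscraper sheaves and by its compatibility with specialization (Theorem \ref{thmcc}), in the spirit of Verdier \cite{Ve}.

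The idea of localizing a sheaf by iterated Artin--Schreier twists is due to Abe \cite{Abe}, who follows Laumon \cite{La}. Abe obtains in this way a characteristic class with $p$ inverted, compatible with push-forward and with nearby cycles. We follow his plan, but replace the motivic descent by an induction along a chain of rational curves, which needs no denominators.

The key to Theorem 2 is a Lefschetz formula with values in $CH_0$, for automorphisms of finite order (Theorem \ref{thmLef}). We prove it by fibering over a curve and inducting on the dimension. The computations on semi-stable schemes follow the pattern of \cite{KS0} and \cite[Section 6.3]{KS}. The use of Brauer traces and equivariant alterations to study conductors goes back to Deligne \cite{Il1} and Vidal \cite{Vi}.

\subsection*{0.5 Plan of the paper}

Section \ref{snc} contains preliminaries on nearby cycles, and Section \ref{scc} constructs the characteristic class. In Section \ref{ssw} we define the Swan class and prove Theorem 1. Section \ref{salt} provides semi-stable alterations and computes their nearby cycles. The Lefschetz formula is proved in Section \ref{sfix}, and Theorem 2 in Section \ref{scomp}.

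Sheaves are constructible sheaves of $\Lambda$-modules, and complexes are bounded with constructible cohomology. Each is defined over a finite subfield of $\Lambda$. The numbers in references to \cite{KS} are those of the arXiv version.

\section{Nearby cycles}\label{snc}

We define the specialization maps in Section \ref{sssp}. Sections \ref{sschain} and \ref{ssAS} contain the two lemmas on which the construction of the characteristic class rests.

\subsection{Specialization}\label{sssp}

For a scheme $Y$ of finite type over a field, let $K(Y,\Lambda)$ be the Grothendieck group of sheaves. For a profinite group $G$, let $R(G)$ be that of continuous $\Lambda$-representations of finite dimension. The map
\begin{equation}
K(Y,\Lambda)\to\prod_{y\in Y}R(G_{\kappa(y)})\label{eqinj}
\end{equation}
is injective. Indeed, suppose a class vanishes at a generic point $\eta$. It then vanishes on a normal connected neighborhood of $\eta$ in $Y_{\rm red}$ where the sheaves involved are locally constant, because $G_{\kappa(\eta)}$ surjects onto the fundamental group. We conclude by noetherian induction. In particular $K(Y,\Lambda)$ is torsion free. The {\it support} of a class is the closure of the set of points where it is non-zero.

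Let $k$ be a field of characteristic $p$, with perfect closure $k^{\rm pf}$ and algebraic closure $\bar k$. For a proper $k$-scheme $Y$ we put
$$\cK(Y)=K(Y_{\bar k},\Lambda)^{\Aut(\bar k/k)},\qquad A(Y)=CH_0(Y_{k^{\rm pf}}).$$
Let $\cK_d(Y)\subset\cK(Y)$ consist of the classes whose support has dimension $\le d$. The rank identifies $\cK_0(Y)$ with the group of $0$-cycles on $Y_{k^{\rm pf}}$.

Let $V$ be a valuation ring with algebraically closed fraction field, in which $\ell$ is invertible. For a separated $V$-scheme of finite presentation, we write $\Psi_V=i^*Rj_*$, where $j$ and $i$ are the inclusions of the generic and the closed fiber. This functor commutes with proper direct images. We use the following two theorems.

\begin{itemize}
\item[(N1)] (\cite[Theorem 4.1]{HS}) The functor $Rj_*$ is an equivalence from complexes on the generic fiber to universally locally acyclic complexes over $V$. Consequently $\Psi_V$ preserves constructibility, commutes with faithfully flat extensions of $V$, and equals $\Psi_{V/{\mathfrak p}}\circ\Psi_{V_{\mathfrak p}}$ for every prime ideal ${\mathfrak p}$.

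\item[(N2)] (\cite[Th\'eor\`eme 2.1]{Or}) Let $g\colon Y\to B$ be of finite type over a noetherian integral scheme on which $\ell$ is invertible, and let $\cF$ be a complex on $Y$. For a geometric point $y$, let $g_{(y)}\colon Y_{(y)}\to B_{(g(y))}$ be the map of strict localizations. After a base change by a modification of $B$, the formation of $Rg_{(y)*}\cF$ commutes with every further base change, for all $y$.
\end{itemize}

Now let $R$ be a discrete valuation ring of characteristic $p$, with fraction field $L$ and residue field $k$, and let $Y$ be proper over $R$. Choose a valuation ring $\bar R$ of $\bar L$ dominating $R$. Such rings are conjugate, and the decomposition group surjects onto $\Aut(\bar k/k)$. Hence $\Psi_{\bar R}$ induces a canonical map
$$\psi\colon\cK(Y_L)\to\cK(Y_k).$$
It preserves $\cK_d$, and on $\cK_0$ it is given by the reduction of points $Y(\bar L)=Y(\bar R)\to Y(\bar k)$. The same reduction of points induces the specialization maps \cite[20.3]{Fu} for all the discrete valuation rings $R^{1/p^m}$. In the limit we obtain
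$$\spe\colon A(Y_L)\to A(Y_k).$$
If $R$ is the local ring at a closed point $x$ of a curve, or at the generic point of a divisor $E$, we write $\psi_x$, $\spe_x$ or $\psi_E$.

\begin{lm}\label{lmhom}
Let $Y$ be proper over $k$ and let $z\in A(Y_{k(u)})$. Then $\spe_xz\in A(Y)$ is the same for all $x\in\bP^1(k)$.
\end{lm}

{\it Proof.} The class $z$ is represented by a cycle defined over $k^{\rm pf}(v)$, where $v^{p^m}=u$ for some $m$. Its closure is a $1$-cycle on the product of $Y_{k^{\rm pf}}$ with the projective $v$-line. The classes $\spe_xz$ are its fibers at rational points, and these are rationally equivalent. \qed

\subsection{A chain of valuations}\label{sschain}

Keep $R$ and $Y$ as above, and let $\varpi$ be a prime element of $R$. In $\bP^1_R$, with coordinate $u$, consider the chain formed by the section $u=0$, the closed fiber and the section $u=\infty$. Blowing up a node of the chain gives a longer chain. A {\it chain model} is a regular scheme $B$ obtained by finitely many such blow-ups.

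We number the components of its chain $E_0,\ldots,E_N$, starting from $u=0$, and put $x_i=E_{i-1}\cap E_i$. Thus $E_0$ and $E_N$ are isomorphic to $\Spec R$, the other $E_i$ are isomorphic to $\bP^1_k$, and the $x_i$ are $k$-rational. At each $x_i$, the functions $\varpi$ and $u$ are Laurent monomials in a regular system of parameters, with a matrix of exponents in $GL_2(\Z)$.

\begin{lm}\label{lmchain}
For every $b\in\cK(Y_{L(u)})$ there is a chain model such that
$$\psi_{x_i}\psi_{E_{i-1}}b=\psi_{x_i}\psi_{E_i}b\qquad\text{in }\cK(Y_k),\quad 1\le i\le N.$$
\end{lm}

{\it Proof.} The class $b$ is defined over a finite extension of $L(u)$. Taking the direct image, we see that a positive multiple of $b$ comes from $Y_{L(u)}$. Since $\cK(Y_k)$ is torsion free, it is enough to treat finitely many sheaves $\cG$ on $Y_{L(u)}$. Extend them to $Y\times_R\bP^1_R$, and take a modification $B'\to\bP^1_R$ as in (N2).

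The indeterminacy of $\bP^1_R\dashrightarrow B'$ is removed by finitely many blow-ups of closed points. Perform only those whose center is a node of the chain. This gives a chain model $B$ for which $B\dashrightarrow B'$ is defined at all the $x_i$.

Fix $x=x_i$, and let $O$ be a localization at a maximal ideal of the integral closure of $\cO_{B,x}$ in $\overline{L(u)}$. For $E=E_{i-1}$ or $E=E_i$, the flag $x\in E$ defines a valuation of rank $2$ of $L(u)$. After a conjugation, it extends to a valuation ring $V$ of $\overline{L(u)}$ dominating $O$. By (N1) we have $\psi_x\psi_E[\cG]=[\Psi_V\cG]$. By (N2), $\Psi_V\cG$ is isomorphic to $i^*Rj_*\cG$ formed over $O$, which does not depend on $E$. \qed

\subsection{Artin--Schreier twists}\label{ssAS}

Fix a non-trivial character ${\mathbb F}_p\to\Lambda^\times$. For a function $g$ on a scheme of characteristic $p$, let $\cL(g)$ be the associated Artin--Schreier sheaf of rank $1$.

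\begin{lm}\label{lmAS}
Let $V_0\subset V$ be a faithfully flat extension of valuation rings of characteristic $p$, with algebraically closed fraction fields $\Omega_0$ and $\Omega=\overline{\Omega_0(u)}$. Assume that $u\notin V$, and that $V\cap\Omega_0(u)$ is stable under $u\mapsto cu$ for all $c\in\overline{\mathbb F}_p^\times$.

Let $U$ be a separated $V_0$-scheme of finite presentation, $g$ a function on $U$, and $\cF$ a sheaf on $U_{\Omega_0}$. Then $\Psi_V(\cF\otimes\cL(ug))$ vanishes at the generic point of every irreducible component of the closed fiber on which $g$ is not constant.
\end{lm}

{\it Proof.} Let $y$ be a geometric generic point of such a component, and let $d$ be the dimension of the component. For $\theta\in\Omega$ put $N(\theta)=\Psi_V(\cF\otimes\cL(\theta g))_y$. We first show that $N(\theta)\ne0$ for only finitely many classes $\theta\in\Omega/V$.

Complete $g$ to a map $(g,g_2,\ldots,g_d)$ to $\bA^d_V$, defined near $y$, which sends $y$ to the generic point $\xi$ of the closed fiber. It is quasi-finite at $y$, so it is finite on strict localizations. The strict henselization of $\bA^d_V$ at $\xi$ is a valuation ring with the same value group as $V$. Let $M$ be its fraction field. The value group is divisible and the residue field is separably closed, so $G_M$ is a pro-$p$ group. Therefore
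$$N(\theta)=(H\otimes\chi_\theta)^{G_M}.$$
Here $H$ is the representation of finite dimension given by the direct image of $\cF$, and $\chi_\theta$ is the character defined by $w^p-w=\theta z_1$, where $z_1$ is the first coordinate.

If $\theta\notin V$, this equation has no root $w$ in $M$. Indeed, $w/\theta^{1/p}$ would be integral, and its residue would be a $p$-th root of $z_1$ in a separable closure of $\kappa(\xi)$. So the characters $\chi_\theta$ are distinct for distinct classes in $\Omega/V$, and only finitely many of their inverses occur in $H$.

Each substitution $u\mapsto cu$ extends to an automorphism of $(\Omega,V)$ over $\Omega_0$. This automorphism preserves $\cF$, $g$ and the given component. Thus $N(u)\ne0$ would imply $N(cu)\ne0$ for all $c\in\overline{\mathbb F}_p^\times$. The elements $cu$ are distinct modulo $V$, and hence $N(u)=0$. \qed

\section{The characteristic class}\label{scc}

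We construct the class $\cc$ by induction on the dimension of the support. Its uniqueness and its compatibility with push-forward then follow from a single argument, given in Section \ref{ssfun}.

\subsection{Construction}

\begin{thm}\label{thmcc}
There is a unique family of homomorphisms $\cc\colon\cK(Y)\to A(Y)$, for the proper schemes $Y$ over all fields of characteristic $p$, with the following properties.

{\rm (1)} On $\cK_0(Y)$, the map $\cc$ sends a $0$-cycle to its class.

{\rm (2)} For a proper scheme over a discrete valuation ring of characteristic $p$, we have $\cc\circ\psi=\spe\circ\cc$.
\end{thm}

Let $Y$ be proper over $k$, let $d\ge1$ and let $a\in\cK_d(Y)$. A {\it coordinate} for $a$ consists of the following data: a closed subscheme $Y'\subset Y$ of dimension $\le d$ containing the support of $a$; an open $U\subset Y'$ containing the generic points of the $d$-dimensional components; and a function $g$ on $U$ which is transcendental over $k$ at each of these points. Coordinates clearly exist.

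Let $a_g\in\cK_d(Y_{k(u)})$ be the extension by zero of $a|_U\otimes\cL(ug)$, and put
\begin{equation}
r_g(a)=a-\psi_0a_g+\psi_\infty a_g.\label{eqr}
\end{equation}
Since $\cL(ug)$ is locally constant on $U\times\bA^1$, the class $\psi_0a_g$ agrees with $a$ on $U$. By Lemma \ref{lmAS} with $V_0=\bar k$, the class $\psi_\infty a_g$ lies in $\cK_{d-1}(Y)$. Hence $r_g(a)\in\cK_{d-1}(Y)$.

\medskip
{\it Proof of existence in Theorem \ref{thmcc}.} On $\cK_0$ we define $\cc$ by (1), and then (2) holds. Let $d\ge1$, and assume that $\cc$ has been defined on $\cK_{d-1}$, for all fields and all $Y$, so that (2) holds. By Lemma \ref{lmhom},
\begin{equation}
\cc(\psi_xb)=\cc(\psi_{x'}b)\qquad\text{for }b\in\cK_{d-1}(Y_{k(u)}),\quad x,x'\in\bP^1(k).\label{eqhom}
\end{equation}
For $a\in\cK_d(Y)$ and a coordinate $g$, put $\cc_g(a)=\cc(r_g(a))$. By (\ref{eqhom}), it equals $\cc(a)$ if $a\in\cK_{d-1}(Y)$.

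\smallskip
{\it Step 1: specialization.} Let $Y$ be proper over $R$ as in Section \ref{sssp}, let $a\in\cK_d(Y_L)$, and put $\bar a=\psi a$. Let $Y'\subset Y$ be closed, $U\subset Y'$ open, and $g$ a function on $U$. Assume that these data restrict to a coordinate $g$ for $a$ and to a coordinate $\bar g$ for $\bar a$. We prove
\begin{equation}
\spe\,\cc_g(a)=\cc_{\bar g}(\bar a).\label{eqkey}
\end{equation}

Take a chain model for $a_g$ by Lemma \ref{lmchain}, and let $E_m$ be the proper transform of the closed fiber of $\bP^1_R$. Put $b_i=\psi_{E_i}a_g$. By Lemma \ref{lmchain}, the sum below telescopes, and
\begin{equation}
\psi\,r_g(a)=\bar a-\psi_{x_1}b_0+\psi_{x_N}b_N
=\bar a+\sum_{0<i<N}(\psi_{x_{i+1}}-\psi_{x_i})b_i.\label{eqtel}
\end{equation}
For $0<i<N$, define a class $b'_i$ over the function field of $E_i$ by
$$b'_i=\bar a\ \ (i<m),\qquad b'_m=\bar a_{\bar g},\qquad b'_i=0\ \ (i>m).$$
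We claim that $b_i-b'_i\in\cK_{d-1}$.

For $i\le m$, the function $u$ is regular at the generic point of $E_i$, and it vanishes there if $i<m$. So $\cL(ug)$ extends to a locally constant sheaf on $U$ over that local ring. By (N1), $b_i$ and $b'_i$ then agree on $U$.

For $i>m$, let $v$ be the valuation defined by $E_i$. We have $v(u)<0$, and $u^{v(\varpi)}\varpi^{-v(u)}$ has transcendental residue. Any extension of $v$ to $\bar L(u)$ is therefore a Gauss valuation in $u/\beta$ for some $\beta\in\bar L^\times$. It is invariant under $u\mapsto cu$, and Lemma \ref{lmAS} gives $b_i\in\cK_{d-1}$. This proves the claim.

The class $(\psi_{x_{i+1}}-\psi_{x_i})b'_i$ is $0$ for $i\ne m$, and is $r_{\bar g}(\bar a)-\bar a$ for $i=m$. So (\ref{eqtel}) becomes
$$\psi\,r_g(a)-r_{\bar g}(\bar a)=\sum_{0<i<N}(\psi_{x_{i+1}}-\psi_{x_i})(b_i-b'_i).$$
By (\ref{eqhom}) for $E_i\simeq\bP^1_k$, the map $\cc$ kills the right hand side. Property (2) for $r_g(a)\in\cK_{d-1}$ now gives (\ref{eqkey}).

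\smallskip
{\it Step 2: independence of the coordinate.} Let $Y$ be proper over $k$. Shrinking $Y'$ or $U$ changes $a_g$ by an element of $\cK_{d-1}$, so by (\ref{eqhom}) it does not change $\cc_g(a)$. It remains to compare two functions $g,g'$ on the same $U$.

Put $h=(1-s)g+sg'$ on $U\times\bA^1$. It gives a coordinate for $a$ over $k(s)$, because a primitive algebraic relation for $h$ over $k[s]$ would specialize to one for $g$. Step 1 at $s=0$ and at $s=1$, together with Lemma \ref{lmhom}, gives
$$\cc_g(a)=\spe_0\,\cc_h(a)=\spe_1\,\cc_h(a)=\cc_{g'}(a).$$
We denote this class by $\cc(a)$. Any two classes have a common coordinate, so $\cc$ is additive on $\cK_d$.

\smallskip
{\it Step 3: property {\rm (2)}.} For $a\in\cK_d(Y_L)$, we have to find data as in Step 1. Let $Y'$ be the reduced closure in $Y$ of the support of $a$. It is flat over $R$, with fibers of dimension $\le d$. The local rings of $Y'$ at the generic points of the $d$-dimensional components of $Y'_k$ have dimension $1$. Hence these points lie in a common affine open \cite[Tag 09NN]{St}. By the Chinese remainder theorem, there is a function $g$ on a neighborhood $U$ of them whose residues are transcendental over $k$.

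By properness, the closure of each $d$-dimensional component of $Y'_L$ contains one of these points. So $U$ meets the component. The function $g$ is transcendental over $L$ on it, again by reduction of a primitive relation. This completes the induction. \qed

\subsection{Uniqueness and functoriality}\label{ssfun}

\begin{pr}\label{prfun}
The family in Theorem {\rm \ref{thmcc}} is unique. It commutes with extensions of the base field. For a morphism $f\colon Y\to Y'$ of proper $k$-schemes, we have $\cc\circ Rf_*=f_*\circ\cc$.
\end{pr}

{\it Proof.} In each of the three cases, let $\theta$ be the difference of the two maps to be compared. It is defined on $\cK(Y)$ and on $\cK(Y_{k(u)})$, and it vanishes on $\cK_0(Y)$. It satisfies $\theta\circ\psi_x=\spe_x\circ\theta$ for $x=0,\infty$, because $\psi$ and $\spe$ commute with field extensions and with proper push-forward.

By Lemma \ref{lmhom}, $\theta(\psi_0a_g)=\theta(\psi_\infty a_g)$. Thus $\theta(a)=\theta(r_g(a))$ for $a\in\cK_d(Y)$, and $\theta=0$ by induction on $d$. \qed

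\section{The Swan class and the conductor formula}\label{ssw}

We apply conductors to sheaves with an action of inertia in Section \ref{sscond}, and prove the conductor formula in Section \ref{sscf}. Section \ref{ssP1} gives a formula for a scheme fibered over $\bP^1$, for use in Section \ref{sfix}.

\subsection{Conductors of nearby cycles}\label{sscond}

Let $I\subset G_K$ be the inertia group, and let $\alpha\colon R(I)\to\Z$ be a homomorphism. For a finite quotient $\bar I$ of $I$, there is a unique virtual projective $\Lambda[\bar I]$-module $P_\alpha$ such that $\alpha(M)=\dim\Hom_{\bar I}(P_\alpha,M)$. For a sheaf $\cH$ with an action of $\bar I$ on an $\bar F$-scheme $Y$ of finite type, we put
$$\alpha(\cH)=[\Hom_{\bar I}(P_\alpha,\cH)]\in K(Y,\Lambda).$$

Every irreducible representation of $G_{\kappa(y)}\times I$ is an external product. If the stalk of $\cH$ at $y\in Y$ has class $\sum_i[A_i\boxtimes M_i]$, then
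\begin{equation}
\alpha(\cH)_y=\sum_i\alpha(M_i)\,[A_i].\label{eqstalk}
\end{equation}
By (\ref{eqinj}), $\alpha(\cH)$ is therefore independent of $\bar I$. For $P$ projective, $\Hom_{\bar I}(P,-)$ is a direct summand of a finite power of the forgetful functor. It follows that $\alpha$ is additive in $\cH$ and commutes with proper direct images.

Let $X$ be proper over $S$, and let $\cG$ be a complex on $X_K$. The sheaves of nearby cycles $R^q\Psi\cG$ on $X_{\bar F}$ carry a continuous action of $G_K$, compatible with its action on $X_{\bar F}$. We put $\alpha(R\Psi\cG)=\sum_q(-1)^q\alpha(R^q\Psi\cG)$. If $\alpha$ is invariant under conjugation by $G_K$, this class lies in $\cK(X_F)$.

We apply this to $\alpha_n=\Sw_K+n\dim$. Let $L$ be a finite normal extension of $K$, with prime element $\varpi_L$ and inertia group $\bar I\subset\Aut(L/K)$. The Brauer character of $P_{\alpha_n}$ is the restriction to the $\ell$-regular elements of the function $s^{(n)}=s^{(n)}_{L/K}$ given by
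\begin{equation}
s^{(n)}(\tau)=-{\rm ord}_L\Bigl(\frac{\tau\varpi_L}{\varpi_L}-1\Bigr)\ \ (\tau\ne1),
\qquad\sum_{\tau\in\bar I}s^{(n)}(\tau)=n|\bar I|\label{eqs}
\end{equation}
\cite[Chapter 19]{Se}. We extend $s^{(n)}$ by zero to $\Aut(L/K)$. Inseparable extensions are allowed here: a power of Frobenius identifies $L$ equivariantly with the separable closure of $K$ in $L$.

\subsection{The conductor formula}\label{sscf}

A {\it compactification} of a separated $K$-scheme $U$ of finite type is an open immersion of $U$ into a proper $S$-scheme. Compactifications form a cofiltered category \cite[Lemma 2.3.1]{KS}. Given $f\colon U\to V$ and a compactification $Y$ of $V$, the map $f$ extends to $X\to Y$ for some compactification $X$ of $U$. Push-forward thus defines $f_!\colon CH_0(\partial_FU)\to CH_0(\partial_FV)$.

\begin{df}
Let $\cF$ be a complex on $U$, let $X$ be a compactification of $U$, and let $j\colon U\to X_K$ be the open immersion. We put
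$$\osw^{(n)}_X\cF=\cc\bigl(\alpha_n(R\Psi j_!\cF)\bigr)\in CH_0(X_F).$$
\end{df}

\begin{thm}\label{thmcf}
The classes $\osw^{(n)}_X\cF$ form an element $\osw^{(n)}_U\cF$ of $CH_0(\partial_FU)$, additive in $\cF$. For $U=\Spec K$ it equals $\Sw_K\cF+n\dim\cF$. For every morphism $f\colon U\to V$ of separated $K$-schemes of finite type, we have
$$\osw^{(n)}_VRf_!\cF=f_!\,\osw^{(n)}_U\cF.$$
\end{thm}

{\it Proof.} Additivity is clear, and the case $U=\Spec K$ is Theorem \ref{thmcc}(1). Let $h\colon X\to Y$ be a morphism of compactifications extending $f$, and let $j'\colon V\to Y_K$ be the open immersion. Proper base change gives a $G_K$-equivariant isomorphism
$$Rh_*R\Psi j_!\cF\simeq R\Psi Rh_*j_!\cF=R\Psi j'_!Rf_!\cF.$$
Both $\alpha_n$ and $\cc$ commute with $h_*$, the latter by Proposition \ref{prfun}. Hence $h_*\osw^{(n)}_X\cF=\osw^{(n)}_YRf_!\cF$. For $f={\rm id}$, this says that the classes form a projective system. For general $f$, it is the formula to be proved. \qed

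\subsection{A formula over the projective line}\label{ssP1}

Let $k$ be algebraically closed of characteristic $p$. For a closed point $x\in\bP^1_k$, put $n_x=1$ if $x\ne\infty$, and $n_\infty=-1$. Let $I_x$ and $R\Psi_x$ denote the inertia group and the nearby cycles for the completion at $x$. The following is Laumon's principle of stationary phase with parameters.

\begin{pr}\label{prP1}
Let $Y$ be proper over $k$, let $g\colon Y\to\bP^1_k$ be a morphism, and let $\cF$ be a complex on $Y$. Let $\Sigma\ni\infty$ be a finite set of closed points of $\bP^1_k$. Assume that $\cF$ vanishes above $\Sigma$, and that $g$ is locally acyclic relatively to $\cF$ outside $\Sigma$. Then
$$\cc(\cF)=-\sum_{x\in\Sigma}\cc\bigl(\alpha_{n_x}(R\Psi_x\cF)\bigr)\qquad\text{in }CH_0(Y).$$
\end{pr}

{\it Proof.} Let $z$ be the coordinate of $\bP^1$, and let $\bar\cL$ be the extension by zero of $\cL(uz)$ to $\bP^1_{k(u)}$. Put $b=[\cF\otimes g^*\bar\cL]$. We have $\cc(\psi_0b)=\cc(\psi_\infty b)$ by Theorem \ref{thmcc} and Lemma \ref{lmhom}. So it suffices to prove
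\begin{equation}
\psi_0b-\psi_\infty b=[\cF]+\sum_{x\in\Sigma}\alpha_{n_x}(R\Psi_x\cF).\label{eqph}
\end{equation}
By (\ref{eqinj}), we may check this on stalks.

Let $V$ be a valuation ring of $\Omega=\overline{k(u)}$ above $u=0$ or $u=\infty$. Let $y$ be a geometric point of $Y$, and put $x=g(y)$ and $H=Rg_{(y)*}\cF$. There is a canonical isomorphism
\begin{equation}
\Psi_V(\cF\otimes g^*\bar\cL)_y\simeq\Psi_V(H\otimes\bar\cL)_x.\label{eqpar}
\end{equation}
To see this, take a finite $\bP^1_V$-scheme $C$ with an action of ${\mathbb F}_p$ whose generic fiber is the smooth projective curve $w^p-w=uz$. The two sides are the isotypic parts, for the same character of ${\mathbb F}_p$, of
$$\bigoplus_{c\mapsto x}R\Gamma\bigl((Y\times_{\bP^1}C)_{(y,c)}\otimes_V\Omega,\cF\bigr)
\quad\text{and}\quad\bigoplus_{c\mapsto x}R\Gamma\bigl(C_{(c)}\otimes_V\Omega,H\bigr).$$
These agree by (N2), since $\bP^1_k$ has no non-trivial modification.

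Suppose $x\notin\Sigma$. Then $H$ is constant. At $u=\infty$, the complex $\Psi_V\bar\cL$ vanishes on $\bA^1$ \cite[1.3.1.2]{La}, so $\psi_\infty b$ vanishes at $y$. Also $\psi_0b=[\cF]$ above $\bA^1$. This gives (\ref{eqph}) at $y$.

Suppose $x\in\Sigma$. Then $H$ is the extension by zero of the complex of $I_x$-modules $(R\Psi_x\cF)_y$. For a representation $M$ of $I_x$, extended by zero, $\Psi_V(M\otimes\bar\cL)_x$ is a local Fourier transform placed in degree $1$. Let $\mu$ run over the slopes of $M$, with multiplicity. By \cite[2.4.2.2, 2.4.3]{La}, the dimension of this transform is as follows:
$$\begin{array}{c|cc}
&u=0&u=\infty\\ \hline
x\ne\infty&0&\sum(\mu+1)\\[2pt]
x=\infty&\sum_{\mu<1}(1-\mu)&\sum_{\mu>1}(\mu-1)
\end{array}$$
These formulas pass from $\overline\Q_\ell$ to $\Lambda$, because $\Lambda$-representations lift virtually. In both rows, the second entry minus the first is $\alpha_{n_x}(M)$. The isomorphism (\ref{eqpar}) is equivariant for the Galois group of the point below $y$. Hence (\ref{eqph}) at $y$ follows from (\ref{eqstalk}). \qed

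\section{Semi-stable alterations}\label{salt}

We need equivariant semi-stable alterations that are finite on the whole open stratum. They are constructed in Section \ref{ssalt}, and their nearby cycles are computed in Section \ref{sstr}.

\subsection{Existence}\label{ssalt}

In this subsection, $S$ is either $\Spec\cO_K$, or $\bP^1_k$ with $k$ algebraically closed of characteristic $p$. A {\it model} is an integral projective flat $S$-scheme.

Let $T$ be the normalization of $S$ in a finite normal extension of its function field. Let $T_0\subset T$ be the inverse image of a non-empty finite set of closed points of $S$. A {\it semi-stable pair} over $(T,T_0)$ is a regular projective flat $T$-scheme $Z$ with a simple normal crossing divisor $D$, subject to two conditions. Over $T\setminus T_0$, the scheme $Z$ is smooth and $D$ has relative normal crossings. Near the fiber at $t\in T_0$, the pair is locally \'etale over
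$$\Spec\cO_{T,t}[z_1,\ldots,z_{d+1}]/(z_1\cdots z_r-\varpi_t),\qquad D=(z_1\cdots z_m=0),\quad m\ge r.$$
We put $W=Z\setminus D$. For $t\in T_0$, we let $W_t$ denote the set of points of $Z_t$ lying on exactly one component of $D$. An automorphism of $(Z,D)$ is {\it admissible} if each component of $D$ is equal to its image or disjoint from it.

Let a finite group $H$ act on a model $Y$ over $S$. A {\it Galois alteration} of $(Y,H)$ consists of a model $Z$ with an action of a finite group $G$ over $S$, a surjection $G\to H$ with kernel $N$, and an equivariant map $\pi\colon Z\to Y$. We require that, for some dense $H$-stable open $V\subset Y$, the group $N$ acts freely on $\pi^{-1}(V)$ and $\pi^{-1}(V)/N\to V$ is a finite universal homeomorphism. We then say that the alteration is {\it free over} $V$. Galois alterations can be composed.

\begin{pr}\label{pralt}
Let $V_0\subset Y$ be a dense open subscheme. There are a dense open $V\subset V_0$ and a Galois alteration $(Z,G)$, free over $V$, with the following properties. The scheme $Z$ and $D=Z\setminus\pi^{-1}(V)$ form a semi-stable pair over some $(T,T_0)$. The group $G$ acts compatibly on $T$, and acts on $(Z,D)$ by admissible automorphisms.
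\end{pr}

This is a variant of theorems of de Jong and Gabber; see \cite{dJ}, \cite[4.4]{Vi} and \cite[Lemme 3.8]{Zh}. We go through the construction in order to obtain the equality $W=\pi^{-1}(V)$ and to cover the case $S=\bP^1_k$.

\medskip
{\it Proof.} We first find such an alteration without admissibility, and with $(Z,D)$ only log smooth over $(T,T_0)$, with geometrically connected generic fiber. We use induction on the dimension $d$ of the generic fiber of $Y$.

If $d=0$, let $Z=T$ correspond to a finite normal extension of $\kappa(S)$ containing $\kappa(Y)$. Let $G$ be the group of pairs in $\Aut(T/S)\times H$ that agree on $\kappa(Y)$, and take $T_0$ large enough.

Let $d\ge1$. Choose $d-1$ elements of $\kappa(Y)^H$ algebraically independent over $\kappa(S)$. Let $B$ be the normalization of $\bP^{d-1}_S$ in the algebraic closure of its function field in $\kappa(Y)$. After replacing $Y$ by the closure of a graph, we have an equivariant map $Y\to B$ whose generic fiber is a geometrically irreducible curve. Shrink $V_0$ so that it is $H$-stable and its reduced geometric generic fiber over $B$ is smooth.

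De Jong's theorem on families of curves \cite[Theorem 2.4]{dJ} now gives the following data (the equivariance also follows from the uniqueness of stable modifications \cite{Te}):
\begin{itemize}
\item a Galois alteration $(Y_1,G_1)$ of $(B,H)$;
\item an equivariant projective semi-stable curve $C\to Y_1$, with an equivariant map $C\to Y$, whose generic fiber is smooth and is the normalization of the reduced base change of the generic fiber of $Y\to B$;
\item a finite $G_1$-stable set of disjoint sections in the smooth locus of $C$, which contain all points of the generic fiber lying above $Y\setminus V_0$.
\end{itemize}
Let $C^\circ$ be the complement of the sections. Let $B'\subset B$ be a small enough $H$-stable dense open, with inverse image $V_1\subset Y_1$. By spreading out from the generic fiber, $C$ is smooth over $V_1$, and $C^\circ|_{V_1}$ is the inverse image of an open subscheme of $V_0$ over which $(C,G_1)$ is free.

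Apply the induction hypothesis to $(Y_1,G_1,V_1)$. It gives $(Z_1,G)$ with open stratum $W_1$, and after shrinking $B'$, the scheme $W_1$ is the inverse image of $V_1$. Put $Z=C\times_{Y_1}Z_1$ and $W=C^\circ\times_{Y_1}W_1$. Then $Z$ is log smooth over $Z_1$ \cite[VI, 1.9]{ILO}, and the induction is complete.

It remains to make $Z$ semi-stable, by base changes of $T$ and by log blow-ups, which do not change $W$. First apply the canonical desingularization of log regular schemes \cite[VIII, 3.4]{ILO}, followed by the barycentric subdivision. Then $Z$ is regular, $D$ has simple normal crossings, and $G$ acts admissibly.

Each cone of the fan of $Z$ \cite{Ka} is now the product of a vertical cone and a horizontal one. The slices of the vertical cones where $\varpi_t$ has order $1$ form a rational polyhedral complex. By admissibility each cell embeds in the quotient by $G$, so this quotient is again such a complex. By \cite[Chapter III, Theorem 4.1]{KKMS}, it has a projective unimodular subdivision after any sufficiently divisible dilation.

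Choose $T'\to T$, normal over $S$, with sufficiently divisible ramification indices above $T_0$. Enlarge $T_0$ so that $\Aut(T'/S)$ acts freely outside its inverse image. Replace $Z$ by its normalized base change, and $G$ by $G\times_{\Aut(T/S)}\Aut(T'/S)$. Pull back the subdivision, and take its product with the horizontal cones. The corresponding equivariant log blow-up is regular and log smooth with reduced fibers, hence semi-stable. Each new cone still embeds in the quotient by the group, so the action is admissible. \qed

\subsection{Traces on nearby cycles}\label{sstr}

We define Brauer traces by a fixed embedding $\zeta\mapsto\tilde\zeta$ of $\Lambda^\times$ into $\overline\Q^\times$. Let $f\colon V\to X$ be a separated morphism of schemes of finite type over a field. Let $\sigma$ be an $X$-automorphism of $V$ which is $\ell$-regular, that is, of finite order prime to $\ell$. The complex $Rf_!\Lambda$ is the sum of its eigen-summands for $\sigma_*$, and we put
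$$[V,\sigma]=\sum_\zeta\tilde\zeta\cdot[(Rf_!\Lambda)_\zeta]\in K(X,\Lambda)\otimes\overline\Q.$$
This class has the following property.
\begin{itemize}
\item[(A)] It is additive for a $\sigma$-stable closed subscheme and its complement. It vanishes if $V$ is a disjoint union of open subschemes permuted by $\sigma$, none of them stable.
\end{itemize}

Suppose that a finite group $G$ acts freely on $W$, and that $W/G\to U$ is a finite universal homeomorphism. A $\Lambda[G]$-module $M$ defines a sheaf $\cF_M$ on $U$. For $\ell$-regular $\rho\in G$, the class $[W,\rho]$ on $U$ corresponds to the class function $\gamma\mapsto\#\{x\in G\mid x^{-1}\gamma x=\rho\}$. Comparing Brauer characters, we obtain
\begin{equation}
[\cF_M]=\frac1{|G|}\sum_\rho\TrB(\rho:M)\,[W,\rho],\qquad
[W/N,\sigma]=\frac1{|N|}\sum_{\rho\mapsto\sigma}[W,\rho].\label{eqBr}
\end{equation}
Here $N\subset G$ is a normal subgroup, $\sigma\in G/N$ is $\ell$-regular, and both sums run over $\ell$-regular $\rho$.

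\begin{pr}\label{prpsi}
Let $S=\Spec\cO_K$, and let $(Z,D)$ be a semi-stable pair over $T=\Spec\cO_L$, with closed point $t$. Let $\sigma$ be an admissible $\ell$-regular automorphism covering $\tau\in\Aut(L/K)$. Let $Z\to X$ be a $\sigma$-invariant morphism to a proper $S$-scheme. Then
$$\alpha_n\bigl(R\Psi[W,\sigma]\bigr)=s^{(n)}_{L/K}(\tau)\cdot[W_t\otimes_F\bar F,\sigma]
\qquad\text{in }K(X_{\bar F},\Lambda)\otimes\overline\Q.$$
\end{pr}

{\it Proof.} Intersections of horizontal components of $D$ are semi-stable over $T$. By (A) and admissibility, each side is the alternating sum of the corresponding terms for the intersections of $\sigma$-stable horizontal components, with the closed fiber as boundary. So we may assume $D=Z_t$.

If $\tau$ is not in the inertia group $\bar I$, it has no fixed point on $t\otimes_F\bar F$, and both sides vanish. Assume $\tau\in\bar I$.

Let ${\cal E}$ be the sheaf of nearby cycles of $T$ over $S$. Its stalk at a point of $t\otimes_F\bar F$ is the permutation module on the $K$-embeddings $L\to\bar K$ inducing that point. This stalk is $\Lambda[\bar I]$, with $I$ acting on one side and $\tau$ on the other. Hence the Brauer trace of $\tau$ on each stalk of $\Hom_{\bar I}(P_{\alpha_n},{\cal E})$ is $s^{(n)}(\tau)$.

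The nearby cycles of $Z$ over $S$ are the sum, over the embeddings $L\to\bar K$, of those of $Z$ over $T$. Let $Z_J^\circ$ be the stratum of points lying exactly on the components in a set $J$. By the computation for semi-stable schemes \cite[3.2]{Il2}, there is a canonical isomorphism
$$R^q\Psi\Lambda\simeq\textstyle\bigwedge^q(\Lambda^J/\Lambda)(-q)\otimes{\cal E}
\qquad\text{on }Z_J^\circ\otimes_F\bar F,$$
and $I$ acts only on ${\cal E}$.

The strata that are not $\sigma$-stable contribute $0$ to the trace. If $Z^\circ_J$ is stable and non-empty, then $\sigma$ fixes each element of $J$, by admissibility. Its contribution is then
$$\sum_q(-1)^q\binom{|J|-1}{q}\cdot s^{(n)}(\tau)\,[Z_J^\circ\otimes_F\bar F,\sigma].$$
This vanishes unless $|J|=1$, and the strata with $|J|=1$ make up $W_t$. \qed

\section{A Lefschetz formula for $0$-cycles}\label{sfix}

In Section \ref{sslam}, we extend the fixed point class of an automorphism of a smooth projective variety to an additive invariant $\lambda$. We compute it by log products in Section \ref{sslog}, and identify it with a characteristic class in Section \ref{ssLef}. The field $k$ is algebraically closed of characteristic $p$.

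\subsection{An additive fixed point class}\label{sslam}

The following invariant is a form of the motivic characteristic class; compare \cite{Ol}.

\begin{pr}\label{prlam}
Let $X$ be projective over $k$. To each quasi-projective $f\colon V\to X$ and each $X$-automorphism $\sigma$ of $V$ of finite order, one can attach $\lambda(V,\sigma)\in CH_0(X)_\Q$ so that the following hold.

{\rm 1.} Property {\rm (A)} holds for $\lambda$.

{\rm 2.} Let a finite group $G$ act on $W$ over $X$, and let a normal subgroup $N$ act freely. If $W/N\to V$ is a $G/N$-equivariant finite universal homeomorphism over $X$, then
$\lambda(V,\sigma)=|N|^{-1}\sum_{\rho\mapsto\sigma}\lambda(W,\rho)$ for $\sigma\in G/N$.

{\rm 3.} If $V$ is smooth and projective, then $\lambda(V,\sigma)=f_*(\Gamma_\sigma,\Delta_V)$, the image of the intersection product of the graph with the diagonal.
\end{pr}

{\it Proof.} Let $CHM(X)$ be the category of Chow motives over $X$ with rational coefficients \cite{CH}. It is generated by the Tate twists of the smooth projective $k$-schemes $f\colon Z\to X$, and its morphisms are cycle classes on the products $Z\times_XZ'$.

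For an endomorphism $\Gamma\in CH_{\dim Z}(Z\times_XZ)_\Q$, put ${\rm tr}\,\Gamma=f_*\Delta_Z^!\Gamma\in CH_0(X)_\Q$. We have ${\rm tr}(\Gamma'\circ\Gamma)={\rm tr}(\Gamma\circ\Gamma')$. Indeed, both are the image of the intersection product of $\Gamma$ and ${}^t\Gamma'$ in $Z\times Z'$, which is a $0$-cycle class on $Z\times_XZ'$. So the trace of a projector defines a homomorphism $c\colon K_0(CHM(X))\to CH_0(X)_\Q$.

The category $DM_c(X)$ of constructible Beilinson motives \cite{CD} has a bounded weight structure \cite{Bo2,He}. Its heart is equivalent to $CHM(X)$, by $Z\mapsto f_!\Q$ \cite{Ji}. Its Grothendieck group equals that of the heart \cite[Theorem 5.3.1]{Bo1}. Hence $c$ is defined on $K_0(DM_c(X))$.

Let a finite group $G$ act on $V$ over $X$. The characters of $\Q[G]$-modules span the functions whose value at $\sigma$ depends only on the conjugacy class of $\langle\sigma\rangle$ \cite[13.1]{Se}. So there is a unique function $\lambda(V,-)$ of this kind such that
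$$c\bigl((f_!\Q\otimes M)^G\bigr)=\frac1{|G|}\sum_{\sigma\in G}{\rm Tr}(\sigma:M)\,\lambda(V,\sigma)$$
for all $\Q[G]$-modules $M$. By Frobenius reciprocity, it is compatible with restriction to subgroups. It is also unchanged when we divide $G$ by a subgroup acting trivially. Thus $\lambda(V,\sigma)$ depends only on the automorphism $\sigma$.

Additivity follows from the localization triangle. In the second part of (A), the motive $f_!\Q$ is a sum of motives induced from proper subgroups of $\langle\sigma\rangle$, so $\lambda$ vanishes on the generators of this group. For 2, the $N$-invariant part of the motive of $W$ is the motive of $V$, by \'etale descent and invariance under finite universal homeomorphisms \cite{CD}. We apply the defining formula to $G/N$-modules.

For 3, note that $(\Gamma_\sigma,\Delta_V)$ is the $0$-dimensional part of $c(T_V)\cap s(V^\sigma,V)$ \cite[Proposition 6.1]{Fu}. So its image in $X$ depends only on the conjugacy class of $\langle\sigma\rangle$. It satisfies the defining formula, as one sees by taking the trace of the projector $|G|^{-1}\sum\sigma\otimes\sigma$. \qed

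\subsection{Logarithmic fixed point classes}\label{sslog}

Let $Z$ be a regular scheme over $k$ or $\cO_K$, and let $D=\bigcup D_j$ be a simple normal crossing divisor. We allow the regular divisors $D_j$ to be disconnected or empty. Recall from \cite[Section 1.3]{KS} the log product $(Z\times Z)^\sim$ and its log diagonal $\Delta_Z$. If $z_j$ is a local equation of $D_j$, the log product is obtained by adjoining units $w_j$ with $1\otimes z_j=w_j(z_j\otimes1)$.

Let $\sigma$ be an admissible automorphism of finite order, and let $Z^\flat$ be the complement of the unstable $D_j$. It contains all the fixed points. The graph of $\sigma$ lifts to a closed immersion $\gamma\colon Z^\flat\to(Z\times Z)^\sim$ \cite[Lemma 5.1.5]{KS}, whose image we denote by $\tG_\sigma$. Put $Z^\sigma_{\log}=\gamma^{-1}(\Delta_Z)$. A geometric point lies in $Z^\sigma_{\log}$ if and only if it is fixed and all the units $\sigma^*z_j/z_j$ take the value $1$ there.

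\begin{lm}\label{lmp}
If $\langle\sigma\rangle$ acts freely on $Z\setminus D$ and its order is not a power of $p$, then $Z^\sigma_{\log}$ is empty.
\end{lm}

{\it Proof.} Replacing $\sigma$ by a power, we may assume that its order is $>1$ and prime to $p$. Let $O$ be the strict henselization at a point of $Z^\sigma_{\log}$. Since $\sigma^*z_j/z_j\equiv1$, averaging makes the equations $z_j$ invariant. Complete them to a regular system of parameters consisting of eigenvectors, and let ${\mathfrak a}$ be generated by the non-invariant ones. Then $\sigma$ acts trivially on the graded ring of $O/{\mathfrak a}$, hence on $O/{\mathfrak a}$. The generic point of $\Spec O/{\mathfrak a}$ is not in $D$, which contradicts freeness. \qed

\begin{lm}\label{lmlog}
Let $Z$ be smooth and projective over $k$, and let $f\colon Z\to X$ be a $\sigma$-invariant morphism to a projective scheme. Then
$f_*(\tG_\sigma,\Delta_Z)_{(Z\times Z)^\sim}=\lambda(Z\setminus D,\sigma)$.
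\end{lm}

{\it Proof.} Put $D_J=\bigcap_{j\in J}D_j$. By (A) and admissibility, $\lambda(Z\setminus D,\sigma)=\sum_J(-1)^{|J|}\lambda(D_J,\sigma)$, where $J$ runs over the sets of stable components. By Proposition \ref{prlam}.3, it suffices to prove the same alternating formula for $\gamma^![\Delta_Z]$. We may work on $Z^\flat$, where all components are stable.

Let $P$ be the log product for $D$, and $P'$ the one for the components other than $D_1$. Let $b\colon P\to P'$ be the canonical map, and let $\Delta'$ be the log diagonal of $P'$. The scheme $b^{-1}(\Delta')$ is locally defined in $Z\times{\mathbf G}_m$ by $z_1(w_1-1)=0$. Hence
$$b^![\Delta']=[\Delta_Z]+[{\mathbf G}_{m,D_1}].$$
The divisor ${\rm pr}_1^{-1}(D_1)\subset P$ is a ${\mathbf G}_m$-torsor over $(D_1\times D_1)^\sim$, and ${\mathbf G}_{m,D_1}$ is the inverse image of $\Delta_{D_1}$. The section $\gamma$ meets this divisor transversally along $D_1$. Applying $\gamma^!$, we get
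$$(\tG_\sigma,\Delta')_{P'}=(\tG_\sigma,\Delta_Z)_P+(\tG_\sigma,\Delta_{D_1})_{(D_1\times D_1)^\sim}.$$
Induction on the number of components gives the formula. \qed

Now let $(Z,D)$ be a semi-stable pair of relative dimension $d$ over $(T,T_0)$, and let $\sigma$ cover the automorphism $\tau$ of $T$ over $S$. Put $P=(Z\times Z)^\sim$ and $Q=(T\times T)^\sim$. The products are taken over $S$ if $S=\Spec\cO_K$, and over $k$ if $S=\bP^1_k$. In the second case we write $F=k$.

The map $P\to Z\times_{T,{\rm pr}_1}Q$ is log smooth and strict, hence smooth, of relative dimension $d$. In particular $P\to Q$ is flat. The scheme $P_\Delta=P\times_Q\Delta_T$ is smooth over $Z$, so the log diagonal $\delta\colon Z\to P_\Delta$ is a regular immersion of codimension $d$. If $t\in T_0$ lies in $T^\tau_{\log}$, then $\gamma$ maps $Z_t^\flat$ into $P_\Delta$, and we define
$$\phi_t(\sigma)=\delta^![Z_t^\flat]\in CH_0(Z^\sigma_{\log}\cap Z_t).$$
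For the other points $t\in T_0$, we put $\phi_t(\sigma)=0$.

\begin{lm}\label{lmphi}
Let $t\in T_0\cap T^\tau_{\log}$.

{\rm 1.} For a $\sigma$-invariant morphism from $Z_t$ to a projective $F$-scheme $X$, the image of $\phi_t(\sigma)$ in $CH_0(X_{\bar F})_\Q$ is $\lambda(W_t\otimes_F\bar F,\sigma)$.

{\rm 2.} If $\tau=1$ and $Z^\sigma_{\log}\subset Z_t$ as sets, then $\phi_t(\sigma)=0$.
\end{lm}

{\it Proof.} 1. Let $Z_i$ be a component of $Z_t$, with the divisors cut out by the other components of $D$. In $(Z\times_TZ)^\sim$, the subscheme $P_\Delta$ is defined by prescribing the product of the $w_j$ for the vertical components. Above $Z_i$, this relation determines $w_i$, and the equation for $w_i$ becomes $1\otimes z_i=0$. Hence $P_\Delta\times_ZZ_i=(Z_i\times_tZ_i)^\sim$.

Since $Z_t$ is reduced, $\phi_t(\sigma)$ is the sum of the classes $(\tG_\sigma,\Delta_{Z_i})$ over the stable $Z_i$. Now apply Lemma \ref{lmlog} and (A).

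2. Here $\gamma$ maps all of $Z^\flat$ into $P_\Delta$. As Gysin maps commute, $\phi_t(\sigma)$ is the intersection of $\delta^![Z^\flat]\in CH_1(Z^\sigma_{\log})$ with the divisor $Z_t$. The line bundle $\cO(Z_t)$ is trivial near $Z_t$, so this intersection is $0$. \qed

\subsection{The Lefschetz formula}\label{ssLef}

\begin{thm}\label{thmLef}
Let $X$ be projective over $k$, let $V\to X$ be quasi-projective, and let $\sigma$ be an $\ell$-regular $X$-automorphism of $V$. Then
$$\cc[V,\sigma]=\lambda(V,\sigma)\qquad\text{in }CH_0(X)\otimes\overline\Q.$$
\end{thm}

{\it Proof.} We use induction on $\dim V$. By (A) and the induction hypothesis, we may assume that $V$ is integral, and we may replace it by any stable dense open subscheme. The case of a point is clear, so let $\dim V\ge1$.

We may assume that $H=\langle\sigma\rangle$ acts freely on $V$. After shrinking $V$, choose an equivariant projective compactification $Y$ with an invariant morphism $Y\to X\times\bP^1$, which extends $V\to X$ and dominates $\bP^1$. Apply Proposition \ref{pralt} over $S=\bP^1_k$. The group $G$ then acts freely on $W$.

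By Lemmas \ref{lmp} and \ref{lmlog}, $\lambda(W,\rho)=0$ if $\ell$ divides the order of $\rho\in G$. By (\ref{eqBr}) and Proposition \ref{prlam}.2, it therefore suffices to prove the theorem for $(W,\rho)$ with $\rho$ $\ell$-regular. Let $\tau$ be the automorphism of $T$ induced by $\rho$.

Shrinking $V$ further, we may assume that the image $\Sigma\subset\bP^1$ of $T_0$ contains $\infty$, and that $\Aut(T/\bP^1)$ acts freely outside $T_0$. Let $t\in T_0$ lie above $x$. If $\tau t=t$, let $s_t(\tau)$ be the value at $\tau$ of the function $s^{(n_x)}$ for the extension of local fields at $t$. Otherwise put $s_t(\tau)=0$. We claim that
\begin{equation}
(\tG_\tau,\Delta_T)_Q=-\sum_{t\in T_0}s_t(\tau)\,[t].\label{eqT}
\end{equation}
For $\tau\ne1$ this is (\ref{eqs}). For $\tau=1$, the left hand side is $-c_1(\Omega^1_T(\log T_0))$. The fixed field of $\Aut(T/\bP^1)$ is $k(z^{1/q})$ for a power $q$ of $p$. By the formula for the different, $\sum s_t(1)[t]$ is the divisor of $d(z^{1/q})$ as a rational section of $\Omega^1_T(\log T_0)$. This proves (\ref{eqT}).

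The log diagonal of $Z$ is the composite of $\delta\colon Z\to P_\Delta$ and of $P_\Delta\to P$, which is a flat base change of $\Delta_T\to Q$. Moreover $\tG_\rho\to\tG_\tau$ is flat. Hence (\ref{eqT}) gives $(\tG_\rho,\Delta_Z)_P=-\sum_ts_t(\tau)\phi_t(\rho)$. Note that $s_t(\tau)\ne0$ only for $t\in T^\tau_{\log}$. By Lemmas \ref{lmlog} and \ref{lmphi}.1,
$$\lambda(W,\rho)=-\sum_ts_t(\tau)\,\lambda(W_t,\rho).$$

On the other hand, consider the eigen-summands of the direct image with compact support of $\Lambda_W$ on $X\times\bP^1$. They vanish above $\Sigma$. They are locally acyclic over $\bP^1\setminus\Sigma$, since there $(Z,D)$ is a smooth relative normal crossing pair over $T$, and $T\to\bP^1$ is \'etale up to a universal homeomorphism.

So Proposition \ref{prP1} applies. We compute its local terms by Proposition \ref{prpsi}; the points $t$ not fixed by $\tau$ contribute $0$. Pushing forward to $X$ by Proposition \ref{prfun}, we get
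$$\cc[W,\rho]=-\sum_ts_t(\tau)\,\cc[W_t,\rho].$$
Since $\dim W_t<\dim V$, the two right hand sides agree. \qed

\section{Comparison with the classes of Kato and Saito}\label{scomp}

We return to $S=\Spec\cO_K$. In Section \ref{ssexpl}, we express both our class and the localized intersection product of \cite{KS} through the classes $\phi_t$. The comparison follows in Section \ref{sscomp}.

\subsection{The semi-stable case}\label{ssexpl}

Let $(Z,D)$ be a semi-stable pair over $T=\Spec\cO_L$, with closed point $t$. Let a finite group $G$ act compatibly on $Z$ and $T$ over $S$, admissibly on $(Z,D)$ and freely on $W$. We write $\tau_\rho\in\Aut(L/K)$ for the image of $\rho\in G$, and $G_{(p)}$ for the set of elements of $p$-power order.

\begin{thm}\label{thmexpl}
Let $W/G\to U$ be a finite universal homeomorphism, and let $X$ be a projective compactification of $U$ such that $W\to U$ extends to $\pi\colon Z\to X$. For every $\Lambda[G]$-module $M$, we have
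$$\osw^{(n)}_X\cF_M=\frac1{|G|}\sum_{\rho\in G_{(p)}}\TrB(\rho:M)\;s^{(n)}_{L/K}(\tau_\rho)\;\pi_*\phi_t(\rho)$$
in $CH_0(X_F)\otimes\overline\Q$.
\end{thm}

{\it Proof.} The base change to $\bar F$ is injective on rational Chow groups, and it commutes with $\cc$. By (\ref{eqBr}), Proposition \ref{prpsi} and Theorem \ref{thmLef}, the left hand side becomes
$$\frac1{|G|}\sum_\rho\TrB(\rho:M)\,s^{(n)}(\tau_\rho)\,\lambda(W_t\otimes_F\bar F,\rho),$$
where $\rho$ runs over the $\ell$-regular elements. If $s^{(n)}(\tau_\rho)\ne0$, then $t\in T^{\tau_\rho}_{\log}$, and the last factor is $\pi_*\phi_t(\rho)$ by Lemma \ref{lmphi}.1. It vanishes for $\rho\notin G_{(p)}$ by Lemma \ref{lmp}. \qed

By Proposition \ref{pralt} and additivity, this computes $\osw^{(n)}$ rationally for every sheaf, in any characteristic.

The localized intersection product $((\ ,\ ))_P$ of \cite[Definitions 3.3.3, 4.3.2]{KS} is the class $[{\cal T}or_{2i}^{\cO_P}]-[{\cal T}or_{2i-1}^{\cO_P}]$ for large $i$.

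\begin{lm}\label{lmloc}
Let $\rho\in G$. Assume that $L$ is separable over $K$, or that $Z^\rho_{\log}\subset Z_t$ as sets. Then
$$((\tG_\rho,\Delta_Z))_{(Z\times_SZ)^\sim}=-s^{(1)}_{L/K}(\tau_\rho)\,\phi_t(\rho)\qquad\text{in }F_0G(Z_t).$$
\end{lm}

{\it Proof.} Under the second assumption, the left hand side does not change if we replace $K$ by the fixed field of $\Aut(L/K)$ \cite[Proposition 4.3.9]{KS}. So we may assume that $L$ is Galois over $K$. Put $\tau=\tau_\rho$. We have
\begin{equation}
((\tG_\tau,\Delta_T))_Q=-s^{(1)}(\tau)\,[t].\label{eqTl}
\end{equation}
For $\tau\ne1$ this is \cite[Corollary 5.1.8]{KS}. For $\tau=1$, the self-intersection is minus the length of $\Omega^1_{T/S}(\log t)$ \cite[Lemma 3.3.5]{KS}. This length is the exponent of the different plus $1$, which equals $s^{(1)}(1)$.

The map $P\to Z\times_TQ$ is smooth, so the non-smooth locus of $P\to Z$ is the inverse image of that of $Q\to T$, and lies in the closed fiber. The maps $P\to Q$ and $h\colon\tG_\rho\to\tG_\tau$ are flat, and $\delta$ is a regular immersion. We may therefore apply the associativity formulas \cite[Lemmas 3.3.6, 3.3.7]{KS}, as in the proof of \cite[Proposition 6.3.2]{KS}:
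$$((\tG_\rho,\Delta_Z))_P=\delta^*((\tG_\rho,P_\Delta))_P
=\delta^*((\Delta_T,\tG_\rho))_Q=\delta^*h^*((\tG_\tau,\Delta_T))_Q.$$
Substitute (\ref{eqTl}). The class $\delta^*[\cO_{Z^\flat_t}]$ is the image of $\phi_t(\rho)$ \cite[Lemma 3.1.4]{KS}, and the lemma follows. \qed

\subsection{The comparison theorem}\label{sscomp}

We recall what we need from \cite{KS}. Let $f\colon V\to U$ be a torsor under a finite group $H$, with $U$ regular, separated and of finite type over $K$. Assume that $f$ is tamely ramified with respect to $K$ \cite[Definition 2.4.1]{KS}; this is automatic in characteristic $0$. Then $V$ has a compactification $Y_0$ with a finite family of Cartier divisors in its boundary, such that the closure of $V\times_UV\setminus\Delta_V$ in the log product meets the log diagonal only in the closed fiber \cite[Lemma 2.4.2, Section 5.2]{KS}.

The class $((\Gamma_\sigma,\Delta_V))^{\log}\in F_0G(\partial_FV)_\Q$ is defined for $\sigma\ne1$, and also for $\sigma=1$ if ${\rm char}\,K=0$ \cite[Theorems 5.3.7, 5.3.9]{KS}. Its component on a compactification $Y$ dominating $Y_0$ is
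\begin{equation}
\frac1{[W:V]}\,g_*\bigl(\bigl((g\times g)^*\Gamma_\sigma,\Delta_Z\bigr)\bigr)_{(Z\times_SZ)^\sim}.\label{eqdef}
\end{equation}
Here $g\colon Z\to Y$ is a regular alteration in which $W=g^{-1}(V)$ is the complement of a simple normal crossing divisor. It is required to map to a compactification of $U$ whose boundary is a Cartier divisor. Cycles on $W\times_UW$ are extended by taking closures. The result is independent of $Z$, by \cite[Corollary 5.3.4]{KS} and the projection formula.

For a $\Lambda[H]$-module $M$, the classes of \cite{KS} are
\begin{align}
\Sw_U\cF_M&=\frac1{|H|}\sum_{\sigma\in H_{(p)},\ \sigma\ne1}\bigl(\dim M-\TrB(\sigma:M)\bigr)\,f_*((\Gamma_\sigma,\Delta_V))^{\log},\label{eqKS1}\\
\oSw_U\cF_M&=-\frac1{|H|}\sum_{\sigma\in H_{(p)}}\TrB(\sigma:M)\,f_*((\Gamma_\sigma,\Delta_V))^{\log},\label{eqKS2}
\end{align}
the second for ${\rm char}\,K=0$. Both are additive for partitions of $U$ into regular subschemes, and this extends $\oSw_U$ to all $U$ and all sheaves \cite[Proposition 7.2.5, Corollary 7.4.5]{KS}.

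\begin{thm}\label{thmcomp}
{\rm 1.} Let $U$ be a regular separated $K$-scheme of finite type. Let $\cF$ be locally constant of constant rank, and tamely ramified on the generic fiber. Then $\sw_U\cF$ and $\Sw_U\cF$ have the same image in $F_0G(\partial_FU)_{\Q(\zeta_{p^\infty})}$.

{\rm 2.} If ${\rm char}\,K=0$, the image of $\osw^{(1)}_U\cF$ is $\oSw_U\cF$, for every separated $K$-scheme $U$ of finite type and every sheaf $\cF$.
\end{thm}

{\it Proof.} Fix a compactification $X$ of $U$. We compare the components in $F_0G(X_F)\otimes\overline\Q$. All the classes are additive for partitions, and tameness passes to subschemes \cite[Proposition 2.4.4]{KS}. By noetherian induction, we may thus replace $U$ by any non-empty open subscheme.

So we may assume that $U$ is regular and integral and, by Chow's lemma, that $X$ is projective. We may also assume that $\cF=\cF_M$ for a connected $H$-torsor $V\to U$ as above. Choose $Y_0$ as above and mapping to $X$. Apply Proposition \ref{pralt} to an $H$-equivariant model of $\kappa(V)$ dominating $Y_0$, and shrink $U$ accordingly. We obtain $(Z,D)$, $G$, $N$ and $\pi\colon Z\to X$, and $G$ acts freely on $W$.

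We check that $Z$ may be used in (\ref{eqdef}). The function fields of $Z/N$ and $Z/G$ are purely inseparable over $\kappa(V)$ and $\kappa(U)$. Intersect the structure sheaves with these subfields. Since Frobenius is finite on these schemes when ${\rm char}\,K=p$, this gives normal compactifications $Y$ of $V$ and $X'$ of $U$ over which $Z$ is finite. They dominate $Y_0$ and $X$. Their boundaries are the supports of Cartier divisors, namely the norms of $D$.

The map $g\colon W\to V$ is finite between regular schemes, hence flat. Its degree is $q|N|$, where $q$ is the inseparable degree. The inverse image of $\Gamma_\sigma$ has degree $q|N|$ over $W$. Its components are the graphs of the lifts $\rho\in G$ of $\sigma$, and $N$ permutes them transitively. Hence $(g\times g)^*\Gamma_\sigma=q\sum_{\rho\mapsto\sigma}\Gamma_\rho$.

If $\sigma\ne1$, then $Z^\rho_{\log}\subset Z_t$ by the choice of $Y_0$. So Lemma \ref{lmloc} applies whenever $((\Gamma_\sigma,\Delta_V))^{\log}$ is defined, and (\ref{eqdef}) gives
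\begin{equation}
f_*((\Gamma_\sigma,\Delta_V))^{\log}=-\frac1{|N|}\sum_{\rho\mapsto\sigma}s^{(1)}(\tau_\rho)\,\pi_*\phi_t(\rho)
\qquad\text{on }X_F.\label{eqfin}
\end{equation}
By Lemma \ref{lmp}, only the elements of $G_{(p)}$ contribute.

Substituting (\ref{eqfin}) in (\ref{eqKS2}), we obtain the right hand side of Theorem \ref{thmexpl} with $n=1$. This proves 2. Substituting it in (\ref{eqKS1}), we obtain
$$\Sw_U\cF=\frac1{|G|}\sum_{\rho\in G_{(p)}\setminus N}\bigl(\TrB(\rho:M)-\dim M\bigr)\,s^{(1)}(\tau_\rho)\,\pi_*\phi_t(\rho).$$
The functions $s^{(1)}$ and $s^{(0)}$ differ only at $\tau=1$. The terms with $\tau_\rho=1$ vanish by Lemma \ref{lmphi}.2. So we may replace $s^{(1)}$ by $s^{(0)}$, and Theorem \ref{thmexpl} identifies the sum with $\sw_U\cF$. \qed

\begin{rmk}\label{rmknorm}
{\rm We have followed the definition of $((\Delta,\Delta))^{\log}$ in \cite[Theorem 5.3.9]{KS}, where the log product is taken over $S$ with its trivial log structure. For $U=\Spec K$, this product is $\Spec\cO_K[w^{\pm1}]/(\varpi(w-1))$, and the self-intersection is $-1$, as in (\ref{eqTl}). This is why $n=1$ occurs in Theorem \ref{thmcomp}.2.

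The formula \cite[(0.7)]{KS} requires the value $0$ for $\Spec K$. It corresponds to the product $(Z\times_{\mathbb S}Z)^\sim$ over the log scheme $S$. For that product, $\Omega^1_{T/S}(\log t)$ is replaced by $\Omega^1_{T/S}(\log/\log)$, and $s^{(1)}$ by $s^{(0)}$. Theorem \ref{thmcf} covers both normalizations, and the class $\Sw_U\cF$ is not affected.}
\end{rmk}

\begin{cor}\label{corKS}
Let $K$ be of any characteristic, and let $U$ and $\cF$ be as in Theorem {\rm \ref{thmcomp}.1}. Let $f\colon U\to V$ be a morphism to a regular separated $K$-scheme of finite type. Assume that all $R^qf_!\cF$ and $R^qf_!\Lambda$ are locally constant and tamely ramified on the generic fiber. Then
$$\Sw_VRf_!\cF=\rank\cF\cdot\Sw_VRf_!\Lambda+f_!\,\Sw_U\cF
\qquad\text{in }F_0G(\partial_FV)_{\Q(\zeta_{p^\infty})}.$$
For $V=\Spec K$ the assumption on $f$ always holds, and we obtain
$$\Sw_KH^*_c(U_{\bar K},\cF)=\rank\cF\cdot\Sw_KH^*_c(U_{\bar K},\Lambda)+\deg\Sw_U\cF.$$
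\end{cor}

{\it Proof.} Put $a=[\cF]-\rank\cF\cdot[\Lambda]$. By \cite[Proposition 2.6.1]{KS}, the inertia groups of $\cF$ on some normal compactification of $U$ over $K$ have orders invertible in $K$. The same then holds on the strata of the fibers of $f$. By Deligne's theorem on Euler characteristics of such sheaves \cite[2.12]{Il1}, the class $Rf_!a$ has rank $0$.

By Theorem \ref{thmcomp}.1, the images of $\osw^{(0)}_Ua$ and $\osw^{(0)}_VRf_!a$ are therefore $\Sw_U\cF$ and $\Sw_VRf_!\cF-\rank\cF\cdot\Sw_VRf_!\Lambda$. The formula is now Theorem \ref{thmcf} applied to $a$. \qed

\end{document}
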